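\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\e}{\epsilon}

\begin{document}
\title[Simultaneous probabilistic Waring problems]{Simultaneous probabilistic Waring
problems\\ for special unitary groups}
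\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simultaneous probabilistic Waring problem asks when several words, evaluated at the
same random point, fall into arbitrary prescribed sets with the frequency expected of
independent uniform elements. We solve this problem for $\SU(n)$ as $n\to\infty$: it
happens if and only if none of the words is a proper power and no two of them are
conjugate up to inversion. There is no other restriction on the words, or on their number
relative to the number of variables. More generally, we determine the asymptotic
correlations of every finite system of non-trivial words.

Two results on subgroups of $\SU(n)$ enter the proof. If two maximal tori are almost
independent in one fixed tensor representation, then they are almost independent in all
representations; and subgroups which are almost independent in pairs are almost
independent jointly.

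Applications include a Waring theorem in which the variables are confined to arbitrary
sets of positive measure.
\end{abstract}

\subjclass{Primary 20P05; Secondary 11B30, 22E46, 60B15, 60B20}

\maketitle

\tableofcontents

\section{Introduction}

Let $F_d$ be the free group on $x_1,\ldots,x_d$, and let $G$ be a finite or compact
group with Haar probability measure $\mu$. Substituting independent $\mu$-random elements
for the $x_i$ gives a random homomorphism $\sigma\colon F_d\to G$, and so every word
$w\in F_d$ gives a random element $\sigma(w)$ of $G$. The probabilistic Waring problem is
to decide when $\sigma(w)$ is almost uniformly distributed. Larsen, Shalev and Tiep
\cite{LST} proved that this holds in the $L^1$ norm on large finite simple groups if
$w$ is a product of two non-trivial words in disjoint sets of variables. Avni, Glazer,
Keevash and Lifshitz \cite[Theorem 1.1(1)]{AGKL} recently proved the same for compact
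simple Lie groups of large rank.

A parallel line of work concerns several words at once. Gowers \cite{Go} showed that in a
quasirandom group the three elements $x,y,xy$ lie in three given dense sets with the
expected probability; strong forms of this for $\SU(n)$ are in \cite{EKLM}. Tao
\cite{Ta} took up the corresponding question for progressions $x,xy,\ldots,xy^{k-1}$, and
the case $k=3$ was extended to all finite simple groups and all quasirandom groups in
\cite{Pe,BHR}. In these patterns each word belongs to a basis of the free group, so it
can be treated as a variable. A general word cannot.

In this paper we study the common generalization of the two problems for $G=\SU(n)$.
We call a system of words $w_1,\ldots,w_k\in F_d$ \emph{mixing} if
\[
\lim_{n\to\infty}\ \sup_{A_1,\ldots,A_k}
\Bigl|\Pr[\sigma(w_1)\in A_1,\ldots,\sigma(w_k)\in A_k]-\prod_{j=1}^k\mu(A_j)\Bigr|=0,
\]
where the $A_j$ range over all Borel subsets of $\SU(n)$. For $k=1$ this is almost
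uniformity in $L^1$. For $k>d$ the joint distribution of the $\sigma(w_j)$ lives on a
null set of $G^k$, so it is essential that only product sets are tested.

Our main theorem identifies the mixing systems.

\begin{thm}\label{main}
For non-trivial words $w_1,\ldots,w_k\in F_d$ the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The system $w_1,\ldots,w_k$ is mixing.
\item No $w_j$ is a proper power, and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\ne j$.
\end{enumerate}
\end{thm}

A product of two disjoint non-trivial words is never a proper power, so for $\SU(n)$ the
case $k=1$ already contains \cite[Theorem 1.1(1)]{AGKL}. The main content of
Theorem~\ref{main} is that it allows any number of arbitrary words. For example, the
words $x$, $y$, $[x,y]$, $[[x,y],y],\ldots$, up to any fixed length, form a mixing
system, although all of them are functions of the first two.

When (ii) fails we can say exactly what happens. Any non-trivial words $w_1,\ldots,w_k$
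can be written as $w_j=v_{b(j)}^{e_j}$, where the $v_b$ are pairwise non-commuting and
are not proper powers. Inverting some $v_b$ if necessary, we may suppose that each $v_b$
is conjugate to a member $u_{a(b)}$ of a system $(u_a)$ satisfying (ii). Take new
variables $y_b$ and $z_a$, and set
\[
\tilde w_j=y_{b(j)}^{-1}\,z_{a(b(j))}^{e_j}\,y_{b(j)}.
\]
These words remember only which of the $w_j$ are powers of a common word or of conjugate
words, and with which exponents. Nothing else matters.

\begin{thm}\label{model}
For all non-trivial words $w_1,\ldots,w_k$,
\[
\Pr[\sigma(w_j)\in A_j\ \text{for all }j]-\Pr[\sigma(\tilde w_j)\in A_j\ \text{for all }j]
\to0
\]
as $n\to\infty$, uniformly in the Borel sets $A_j\subseteq\SU(n)$.
\end{thm}

It is observed in \cite{LST} that an almost uniform word still represents almost all
elements when its argument is restricted to a set of measure tending to $1$.
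Theorem~\ref{main} lets us restrict each variable to a set of any fixed positive measure.

\begin{cor}\label{dense}
Fix $\delta>0$, and let $A_1,\ldots,A_d,A$ be Borel subsets of $\SU(n)$ of measure at
least $\delta$. The following hold as $n\to\infty$, uniformly in these sets.
\begin{enumerate}[\rm(i)]
\item Let $w\in F_d$ be non-trivial, not a proper power, and not conjugate to any
$x_i^{\pm1}$. If the $g_i$ are independent and uniform in $A_i$, then the distribution of
$w(g_1,\ldots,g_d)$ is within $o(1)$ of $\mu$ in $L^1$. In particular
$\mu(w(A_1,\ldots,A_d))\to1$.
\item Let $v_1,\ldots,v_k$ be distinct words in $x_2,\ldots,x_d$. Then
$\sigma(x_1v_1),\ldots,\sigma(x_1v_k)$ all lie in $A$ with probability $\mu(A)^k+o(1)$.
\end{enumerate}
\end{cor}

Part (i) extends Gowers' theorem from $xy$ to all the words for which it can hold, and
part (ii) is a non-commutative counterpart of the polynomial Szemer\'edi theorem.

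The proof of Theorem~\ref{main} treats eigenvectors and eigenvalues separately. For a
function $f$ on $G$, let $f^\natural(g)=\int f(h^{-1}gh)\,d\mu(h)$. The first half of the
proof shows that only the conjugacy classes of the word values can be correlated.

\begin{thm}\label{classes}
If $w_1,\ldots,w_k$ are pairwise non-commuting words, then
\[
\E\prod_{j=1}^kf_j(\sigma(w_j))-\E\prod_{j=1}^kf_j^\natural(\sigma(w_j))\to0
\]
as $n\to\infty$, uniformly in the Borel functions $f_j\colon\SU(n)\to[-1,1]$.
\end{thm}

This is deduced from two deterministic statements, which do not involve words. For a
closed subgroup $H\le G$ and a unitary representation $\pi$ of $G$, let $P_H$ be the
orthogonal projection onto the $H$-fixed vectors. Let $\rho_\pi(H,K)$ be the norm of
$P_HP_K$ on the orthogonal complement of the $G$-fixed vectors, and put
$\rho(H,K)=\sup_\pi\rho_\pi(H,K)$. Write $\g=\mathfrak{su}(n)$.

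\begin{thm}\label{tori}
Let $n$ be larger than an absolute constant, and let $H,K$ be closed subgroups of
$\SU(n)$ such that $H$ contains a maximal torus. Then
\[
\rho(H,K)\le\max\bigl(\rho_{\g^{\otimes4}}(H,K),\,1/n\bigr)^{1/18}.
\]
\end{thm}

\begin{thm}\label{joint}
Let $H_1,\ldots,H_k$ be closed subgroups of $\SU(n)$, $n\ge2$, with
$\rho(H_i,H_j)\le\e$ for $i\neq j$. If $f_j\colon\SU(n)\to[-1,1]$ is a Borel function
invariant under left translation by $H_j$, then
\[
\Bigl|\int\prod_{j=1}^kf_j\,d\mu-\prod_{j=1}^k\int f_j\,d\mu\Bigr|
\le k^3(\e+n^{-1/2})^{1/2}.
\]
\end{thm}

The second half of the proof concerns class functions. We show that a word which is not a
proper power is, with high probability, a submersion with bounds independent of $n$.
This yields an integration by parts formula, which reduces the problem to the known
central limit theorem for traces of words.

Several ideas are borrowed. Proving a multilinear inequality along a heat flow goes back
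to \cite{CLL}, and adapting the covariance of the flow so as to stay in isotropic
position is in the spirit of \cite{El}. Alternating products of elements of two tori are
used to build unitary designs in \cite{NHMW}. Our integration by parts follows the
pattern of Malliavin calculus, and is close to the conjugate variables of \cite{Vo}; its
error term is estimated by the polynomial method of \cite{CGTV,MS}. The main results that
we quote are the strong convergence theorem of \cite{BC} and the central limit theorem of
\cite{Ra,MSS}.

We obtain no rate of convergence in Theorem~\ref{main}, and we do not prove its analogue
for finite simple groups of large rank. Both halves of the argument differentiate along
the group, and we do not know how to replace this in the finite case.

Section 2 contains the quoted results and two estimates in the free group. Theorem
\ref{tori} is proved in Section 3, and Theorems \ref{joint} and \ref{classes} in Section
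4. The integration by parts formula is established in Section 5 and applied to class
functions in Section 6. In Section 7 we deduce Theorems \ref{main} and \ref{model} and
Corollary \ref{dense}.

\section{Words in random matrices}

From now on $G=\SU(n)$. We give $\g$ the inner product $\langle X,Y\rangle=-\tr(XY)$,
with norm $|X|$ and orthonormal basis $(X_\alpha)$. Operator norms are written
$\Vert\cdot\Vert$. For $b=\sum b_uu\in\R F_d$ we put $b^*=\sum b_uu^{-1}$, and
$\Vert b\Vert_\red$ is the norm of $b$ acting on $\ell^2(F_d)$. If $\pi$ is a
representation of $G$, we extend $\pi\sigma$ linearly to $\R F_d$.

\begin{theor}[\cite{BC}]\label{strong}
Let $\pi_n$ be either the adjoint representation $\g$, or the orthogonal complement of
the invariants in $\g^{\otimes4}$. For all $b\in\R F_d$ and $\e>0$, the probability that
$\Vert\pi_n\sigma(b)\Vert\le\Vert b\Vert_\red+\e$ tends to $1$ as $n\to\infty$.
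\end{theor}

In \cite{BC} this is proved for the irreducible representations of $\Un(n)$ with a fixed
non-trivial signature. The representations $\pi_n$ involve only finitely many signatures,
and they factor through $\mathrm{PU}(n)$, so the form above follows.

\begin{theor}[\cite{Ra,MSS}]\label{clt}
Let $w_1,\ldots,w_k$ satisfy condition {\rm(ii)} of Theorem~\ref{main}. As
$n\to\infty$, the random variables $\tr\sigma(w_j^m)$, for $1\le j\le k$ and $m\ge1$,
converge in joint moments, and hence in distribution, to $\sqrt m\,Z_{j,m}$, where the
$Z_{j,m}$ are independent standard complex Gaussians.
\end{theor}

This too is stated for $\Un(n)$. However, a polynomial of degree less than $n$ in the
matrix entries and their conjugates has the same integral over $\Un(n)$ and over
$\SU(n)$. Theorem~\ref{clt} implies that
\begin{equation}\label{traces}
\E|\tr\sigma(v)|^2=O_v(1)\qquad\text{for every }1\ne v\in F_d.
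\end{equation}

For $u\in F_d$ and $L\ge1$, set $a_L(u)=L^{-1}(u+u^2+\cdots+u^L)$. The next lemma is a
version of the averaging argument of Powers \cite{Po}.

\begin{lem}\label{powers}
If $u,v\in F_d$ do not commute, then $\Vert a_L(u)^*a_L(v)\Vert_\red\le2/\sqrt L$.
\end{lem}

\begin{proof}
The elements $u,v$ freely generate a subgroup $\Gamma$, and we may compute the norm on
$\ell^2(\Gamma)$. Let $Q$ be the projection onto the span of the reduced words in $u,v$
which begin with $u^{\pm1}$. The operators $u^{-m}(1-Q)$ have pairwise orthogonal ranges,
and so do the operators $v^{-m}Q$. Hence $a_L(u)^*(1-Q)$ and $Qa_L(v)$ both have norm at
most $L^{-1/2}$.
\end{proof}

The Fox derivatives $\partial_i\colon F_d\to\Z F_d$ are defined by
$\partial_ix_j=\delta_{ij}$ and $\partial_i(uv)=\partial_iu+u\,\partial_iv$. They satisfy
$w-1=\sum_i\partial_iw\cdot(x_i-1)$. Put
\[
s(w)=\sum_{i=1}^d\partial_iw\,(\partial_iw)^*.
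\]
If $w$ has length $l$, then $0\le s(w)\le l^2$ in every unitary representation of $F_d$.

\begin{lem}\label{gap}
If $w\ne1$ is cyclically reduced and is not a proper power, then $s(w)$ is invertible on
$\ell^2(F_d)$.
\end{lem}

\begin{proof}
Let $l$ be the length of $w$. Each occurrence of $x_i$ contributes to $\partial_iw$ the
prefix of $w$ preceding it, and each occurrence of $x_i^{-1}$ contributes minus the
prefix ending with it. As $w$ is cyclically reduced, the prefixes occurring in a given
$\partial_iw$ have distinct lengths modulo $l$, so they lie in distinct cosets
$\langle w\rangle u$. Therefore $s(w)-l$ is a signed sum of at most $l^2$ elements
$g\notin\langle w\rangle$. For such $g$ the words $w$ and $gwg^{-1}$ do not commute,
because $w$ is not a proper power. Writing $a=a_L(w)$, Lemma~\ref{powers} gives
$\Vert a^*ga\Vert_\red\le2/\sqrt L$, and so
\begin{equation}\label{lower}
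\langle s(w)a\eta,a\eta\rangle\ge l\Vert a\eta\Vert^2-2l^2L^{-1/2}
\end{equation}
for every unit vector $\eta\in\ell^2(F_d)$. Fix $L>4l^2$.

If $s(w)$ is not invertible, there are unit vectors $\eta_m$ with
$(\partial_iw)^*\eta_m\to0$ for all $i$. Then
$(w^{-1}-1)\eta_m=\sum_i(x_i^{-1}-1)(\partial_iw)^*\eta_m\to0$, whence
$a\eta_m-\eta_m\to0$. The left hand side of \eqref{lower} now tends to $0$, while the
right hand side has a positive limit. This is a contradiction.
\end{proof}

\section{Pairs of subgroups}

In this section we prove Theorem~\ref{tori}. The point is that vectors fixed by a torus
are detected by a polynomial of degree four in the Lie algebra, in all representations at
once.

Let $\pi$ be a non-trivial irreducible unitary representation of $G$. We extend its
differential to tensors by $\pi(Y_1\otimes\cdots\otimes Y_r)=\pi(Y_1)\cdots\pi(Y_r)$. The
tensor $\Omega=\sum_\alpha X_\alpha\otimes X_\alpha$ acts by a scalar $-\kappa$, where
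$\kappa=\kappa_\pi>0$. Thus $\sum_\alpha\Vert\pi(X_\alpha)v\Vert^2=\kappa\Vert v\Vert^2$,
and by iteration
\begin{equation}\label{casimir}
\sum_{\alpha_1,\ldots,\alpha_r}
\Vert\pi(X_{\alpha_1})\cdots\pi(X_{\alpha_r})v\Vert^2=\kappa^r\Vert v\Vert^2.
\end{equation}
By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{quartic}
\Vert\pi(B)\Vert\le\kappa^2|B|\qquad\text{for all }B\in\g^{\otimes4}.
\end{equation}

Let $T\le H$ be a maximal torus of $G$, let $Y_1,\ldots,Y_{n-1}$ be an orthonormal basis
of its Lie algebra, and set
\[
D=\sum_{i=1}^{n-1}Y_i\otimes Y_i-\frac{\Omega}{n+1}.
\]
Then $D$ is orthogonal to $\Omega$, and $|D|^2\le n$. The operator $\pi(D)$ is
self-adjoint, and it acts on the $T$-fixed vectors by the scalar $\kappa/(n+1)$. Hence
\begin{equation}\label{detect}
\Vert P_Hv\Vert\le\Vert P_Tv\Vert\le\frac{n+1}{\kappa}\Vert\pi(D)v\Vert.
\end{equation}

\begin{lem}\label{variance}
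If $n$ is larger than an absolute constant, then
$\tr(\pi(D)^2)\le5\kappa^2n^{-3}\dim\pi$.
\end{lem}

\begin{proof}
For $n\ge4$ the symmetric square of $\g_\C$ is the sum
$\C\oplus\g_\C\oplus V_+\oplus V_-$ of four non-isomorphic irreducible representations,
where $\dim V_\pm=n^2(n\mp1)(n\pm3)/4$. The tensor $D$ is symmetric, orthogonal to
$\Omega$, and fixed by the normalizer of $T$, which fixes no non-zero vector of $\g_\C$.
So $D\in V_+\oplus V_-$.

The Hermitian form $B\mapsto\tr(\pi(B)^*\pi(B))/\dim\pi$ on $\g_\C^{\otimes2}$ is
$G$-invariant and positive semidefinite, and by \eqref{casimir} its trace is $\kappa^2$.
By Schur's lemma, $V_+$ and $V_-$ are orthogonal for this form, and its restriction to
$V_\pm$ is at most $\kappa^2|B|^2/\dim V_\pm$. Its value at $D$ is therefore at most
$n\kappa^2/\dim V_-$, which is at most $5\kappa^2n^{-3}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
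Let $\theta=\max(\rho_{\g^{\otimes4}}(H,K),1/n)$; we may assume $\theta<1$. Let $m$ be
the least positive integer with $\theta^{2m-1}\le n^{-4}$. Since $\theta\ge1/n$, we have
$\theta^{2m-1}\ge n^{-6}$. Let $\nu$ be the distribution of $h_1k_1\cdots h_mk_m$, where
the factors are independent and Haar distributed in $H$ and $K$ respectively. In any
representation $\nu$ acts as $(P_HP_K)^m$.

Recall that $\Vert(PQ)^m\Vert=\Vert PQ\Vert^{2m-1}$ for orthogonal projections $P,Q$.
Hence the averages of $\Ad(g^{-1})^{\otimes4}(D\otimes D)$ with respect to $\nu$ and to
$\mu$ differ by a tensor of norm at most $\theta^{2m-1}|D|^2\le n^{-3}$. Now apply $\pi$.
The $\mu$-average of $\pi(g)^{-1}\pi(D)^2\pi(g)$ is the scalar $\tr(\pi(D)^2)/\dim\pi$,
so Lemma~\ref{variance} and \eqref{quartic} give
\[
\int\Vert\pi(D)\pi(g)v\Vert^2\,d\nu(g)\le6\kappa^2n^{-3}
\]
for every unit vector $v$. By \eqref{detect}, for large $n$,
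\[
\Vert(P_HP_K)^mv\Vert\le\int\Vert P_H\pi(g)v\Vert\,d\nu(g)\le\sqrt6\,(n+1)n^{-3/2}
\le n^{-1/3}.
\]
Thus $\rho_\pi(H,K)^{2m-1}\le n^{-1/3}\le\theta^{(2m-1)/18}$. This holds for every
non-trivial irreducible $\pi$, and the theorem follows.
\end{proof}

\section{Families of subgroups}

Here we prove Theorem~\ref{joint} and combine it with Theorem~\ref{tori} to obtain
Theorem~\ref{classes}. Integrals are with respect to $\mu$ unless another measure is shown.

\begin{lem}\label{codim}
A proper Lie subalgebra $\h$ of $\g$ has codimension $r\ge n$.
\end{lem}

\begin{proof}
The kernel of the action of $\h$ on $\h^\perp$ is an ideal of $\g$, hence is zero. So
$\dim\h\le r(r-1)/2$, and $n^2-1\le r(r+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{joint}]
Convolving with a smooth approximate identity on the right, we may assume that the $f_j$
are smooth. For a probability measure $\nu$ on $G$, put
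$f_j^\nu(g)=\int f_j(gh)\,d\nu(h)$. This function is again smooth, left $H_j$-invariant
and bounded by $1$, and it has the same integral as $f_j$. Fix a sign $\varsigma=\pm1$,
let $\eta=k^2(\e+n^{-1/2})^{1/2}$, and define
\[
\Phi(\nu)=\varsigma\int\prod_jf_j^\nu-\eta\sum_j\int(f_j^\nu)^2.
\]
This is continuous on the weak-$*$ compact set of probability measures. Choose $\nu$
maximizing it, and write $F_j=f_j^\nu$. We claim that all the $F_j$ are constant. Granting
this, we compare $\Phi(\nu)$ with the value of $\Phi$ at the point mass at $1$, and find
\[
\varsigma\Bigl(\int\prod_jf_j-\prod_j\int f_j\Bigr)\le k\eta,
\]
which is the theorem.

Regard elements of $\g$ as left-invariant vector fields. The kernel of the positive
semidefinite form $(X,Y)\mapsto\sum_j\int XF_j\cdot YF_j$ consists of those $X$ which
annihilate every $F_j$, so it is a subalgebra. If the claim fails, then this subalgebra
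is proper, and the form has rank $r\ge n$ by Lemma~\ref{codim}. Choose
$Y_1,\ldots,Y_r\in\g$ orthonormal for the form, and put
$Z_j=(Y_1F_j,\ldots,Y_rF_j)$. Then $Z_j\colon G\to\R^r$ is left $H_j$-invariant, and
\begin{equation}\label{isotropic}
\sum_j\int Z_jZ_j^{\mathsf t}=I_r.
\end{equation}

Convolve $\nu$ on the left with the uniform measure on the $2r$ elements
$\exp(\pm tY_a)$. This replaces $F_j$ by $F_j+\frac{t^2}{2r}\sum_aY_a^2F_j+O(t^4)$. The
coefficient of $t^2$ in the resulting change of $\Phi$ cannot be positive. Integrating by
parts and using \eqref{isotropic}, we obtain
\begin{equation}\label{critical}
2\eta r\le\varsigma\sum_{i\ne j}\int\langle Z_i,Z_j\rangle\prod_{m\ne i,j}F_m
\le\sum_{i\ne j}\int|\langle Z_i,Z_j\rangle|.
\end{equation}

To estimate the right hand side, let $M_j=Z_jZ_j^{\mathsf t}/|Z_j|$, with $M_j=0$ where
$Z_j=0$, and give matrices the Hilbert--Schmidt inner product. Then $M_j$ is left
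$H_j$-invariant, and $\int|M_j|^2=\int|Z_j|^2\le r$. Moreover
\[
\Bigl|\int M_j\Bigr|^2\le\iint|\langle Z_j(g),Z_j(h)\rangle|
\le\Bigl(\iint\langle Z_j(g),Z_j(h)\rangle^2\Bigr)^{1/2}
=\Bigl|\int Z_jZ_j^{\mathsf t}\Bigr|\le\sqrt r,
\]
by \eqref{isotropic}. Applying the hypothesis $\rho(H_i,H_j)\le\e$ in the left regular
representation to each matrix entry, we get
$\int\langle M_i,M_j\rangle\le\sqrt r+\e r$. Since
$\langle Z_i,Z_j\rangle^2=|Z_i||Z_j|\langle M_i,M_j\rangle$, it follows that
\[
\int|\langle Z_i,Z_j\rangle|\le\Bigl(\int|Z_i||Z_j|\Bigr)^{1/2}
\Bigl(\int\langle M_i,M_j\rangle\Bigr)^{1/2}\le r(\e+n^{-1/2})^{1/2}.
\]
So the right hand side of \eqref{critical} is at most $\eta r$. This contradiction proves
the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classes}]
We may assume $k\ge2$. Let $H_j$ be the centralizer of $\sigma(w_j)$ in $G$; it contains
a maximal torus. In any representation, $a_L(w_j)$ acts as the identity on the
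$H_j$-fixed vectors. Hence, for $i\neq j$,
\[
\rho_{\g^{\otimes4}}(H_i,H_j)\le\Vert\pi_n\sigma(a_L(w_i)^*a_L(w_j))\Vert,
\]
where $\pi_n$ is the complement of the invariants in $\g^{\otimes4}$. Since $L$ is
arbitrary, Theorem~\ref{strong} and Lemma~\ref{powers} show that the left hand side tends
to $0$ in probability. By Theorem~\ref{tori}, so does
$\e(\sigma)=\max_{i\ne j}\rho(H_i,H_j)$.

For fixed $\sigma$, the function $h\mapsto f_j(h^{-1}\sigma(w_j)h)$ is left
$H_j$-invariant and has integral $f_j^\natural(\sigma(w_j))$. Theorem~\ref{joint} gives
\[
\Bigl|\int\prod_jf_j(h^{-1}\sigma(w_j)h)\,d\mu(h)-\prod_jf_j^\natural(\sigma(w_j))\Bigr|
\le k^3(\e(\sigma)+n^{-1/2})^{1/2}.
\]
Take expectations, and note that $h^{-1}\sigma h$ has the same distribution as $\sigma$.
\end{proof}

\section{Integration by parts}

In this section and the next, $w_1,\ldots,w_k$ are fixed cyclically reduced words of
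length at most $l$ satisfying condition (ii) of Theorem~\ref{main}. The letter $C$
denotes positive constants depending only on these words and on $d$.

We now identify $\g$ and $\g^d$ with the right-invariant vector fields on $G$ and $G^d$.
Thus a function $f$ on $G$ has a gradient $\nabla f\colon G\to\g$ and a Laplacian
$\Delta f=\sum_\alpha X_\alpha^2f$, and similarly on $G^d$. In these terms the
differential of $\sigma\mapsto\sigma(u)$ is
\begin{equation}\label{fox}
(Y_1,\ldots,Y_d)\mapsto\sum_i\Ad\sigma(\partial_iu)Y_i.
\end{equation}
Let $J_j\colon\g^d\to\g$ be this map for $u=w_j$, and let
$S_j=J_jJ_j^*=\Ad\sigma(s(w_j))$. By Lemma~\ref{gap} there is $c>0$ with $s(w_j)\ge3c$ on
$\ell^2(F_d)$ for all $j$. Fix a smooth real function $\psi$ on $[0,l^2]$ with
$\psi(x)=1/x$ for $x\ge c$. Let $(E_\alpha)$ be an orthonormal basis of $\g^d$, and define
\[
R_j=\psi(S_j)J_j\colon\g^d\to\g,\qquad
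\beta_j=\sum_\alpha(E_\alpha R_j)E_\alpha\in\g.
\]
Here $E_\alpha R_j$ is the derivative of the operator-valued function $R_j$ along
$E_\alpha$. Note that $J_jR_j^*=1$ wherever $S_j\ge c$.

The vector $\beta_j$ will be the error term in our formula. It is a sum of about $dn^2$
vectors of bounded length, and we need to show that it has length $O(\sqrt n)$. The
following lemma is an instance of the polynomial method; compare \cite{CGTV,MS}.

\begin{lem}\label{poly}
Let $q\ge2$, and let $\Psi(n)$ be a real-valued linear combination, with coefficients
independent of $n$, of terms $\E[\tr\sigma(v_1)\tr\sigma(v_2)\tr\sigma(v_3)]$, where in
each term the words $v_i$ have total length at most $q$. Suppose that
$|\Psi(n)|\le Kn^4$ for all $n\ge2$, and that $\Psi(n)=O(n)$ as $n\to\infty$. Then
$|\Psi(n)|\le(18q^4)^6Kn$ for all $n\ge2$.
\end{lem}

\begin{proof}
For $n>q$ we may integrate over $\Un(n)$ instead of $\SU(n)$. By the Weingarten formula
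\cite{CS}, $\Psi(n)$ is then a linear combination of powers of $n$ multiplied by products
of Weingarten functions, one for each variable, whose orders add up to at most $q$. The
Weingarten function of order $m$ is
\[
\tau\mapsto\frac1{m!}\sum_{\lambda\vdash m}
\frac{\chi_\lambda(1)\chi_\lambda(\tau)}{\prod_{(a,b)\in\lambda}(n+b-a)}.
\]
Hence $\Psi(n)\prod_{|j|<q}(n+j)^q$ agrees with a polynomial for $n>q$. In view of the
growth of $\Psi$, we can write
\[
\Psi(n)=n^4\frac{P(1/n)}{Q(1/n)},\qquad Q(x)=\prod_{j=1}^{q-1}(1-j^2x^2)^q,
\]
where $P$ is a real polynomial of degree at most $3q^2$ which is divisible by $x^3$.

Let $n_0=18q^4$. For $n\ge n_0$ we have $1/2\le Q(1/n)\le1$, and so $|P(1/n)|\le K$. On
the interval $[0,1/n_0]$, Markov's inequality gives $\sup|p'|\le n_0^2\sup|p|$ for every
polynomial $p$ of degree at most $3q^2$. Each point of this interval is within
$1/(2n_0^2)$ of some $1/n$ with $n\ge n_0$. Thus $\sup|P|\le K+\frac12\sup|P|$, that is,
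$\sup|P|\le2K$. Consequently $\sup|P'''|\le2n_0^6K$, and $|P(x)|\le n_0^6Kx^3/3$. This
proves the lemma for $n\ge n_0$. For $n<n_0$ we simply use $Kn^4\le n_0^3Kn$.
\end{proof}

\begin{propo}\label{score}
We have $\Vert R_j\Vert\le C$, and $\Vert YR_j\Vert\le C|Y|$ for $Y\in\g^d$. Moreover,
$\E|\beta_j|^2\le Cn$.
\end{propo}

\begin{proof}
We drop the index $j$. The first bound is clear. Let $\sT_m$ and $\sU_m$ be the Chebyshev
polynomials of the first and second kinds, and expand
$\psi(x)=\sum_mc_m\sT_m(2x/l^2-1)$. As $\psi$ is smooth, the $c_m$ decay faster than any
power of $m$. Put $S'=2S/l^2-1$, so that $\Vert S'\Vert\le1$, and set
\[
R^{(m)}=\sT_m(S')J,\qquad\beta^{(m)}=\sum_\alpha(E_\alpha R^{(m)})E_\alpha.
\]

Let $Y\in\g^d$ be a unit vector. Since $\Vert\ad X\Vert\le2|X|$ for $X\in\g$, we have
$\Vert YJ\Vert\le C$ and $\Vert YS'\Vert\le C$. Differentiating the recurrence
$\sT_{m+1}=2x\sT_m-\sT_{m-1}$ gives
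\[
Y(\sT_m(S'))=\sU_{m-1}(S')\,(YS')+2\sum_{i=1}^{m-1}\sU_{m-1-i}(S')\,(YS')\,\sT_i(S').
\]
On $[-1,1]$ we have $|\sT_i|\le1$ and $|\sU_{i-1}|\le i$. Hence
$\Vert YR^{(m)}\Vert\le C(m+1)^2$. Summing over $m$ proves the second bound and shows that
$\beta=\sum_mc_m\beta^{(m)}$. It also shows that
\begin{equation}\label{crude}
|\beta^{(m)}|\le C(m+1)^2n^2.
\end{equation}

The $i$-th component of $R^{(m)}$ is $\Ad\sigma(b)$, where $b\in\R F_d$ does not depend on
$n$ and is supported on words of length at most $C(m+1)$. For a single word $z$, by
\eqref{fox}, the derivative of $\Ad\sigma(z)$ along $X_\alpha$ in the $i$-th variable,
applied to $X_\alpha$, is $[\Ad\sigma(\partial_iz)X_\alpha,\Ad\sigma(z)X_\alpha]$. Here
$\partial_iz$ is a signed sum of prefixes $u$ of $z=uv$. The identity
$\sum_\alpha X_\alpha BX_\alpha=-\tr(B)I+B/n$ implies that
\[
\sum_\alpha[X_\alpha,\Ad(g)X_\alpha]=\tr(g^{-1})g-\tr(g)g^{-1}\qquad(g\in G).
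\]
It follows that $\beta^{(m)}$ is a linear combination, with coefficients independent of
$n$, of the matrices
\[
\tr\sigma(v^{-1})\cdot\sigma(uvu^{-1})-\tr\sigma(v)\cdot\sigma(uv^{-1}u^{-1}),
\]
where $u$ and $v$ have length at most $C(m+1)$. The terms with $v=1$ vanish. A unitary
matrix has Hilbert--Schmidt norm $\sqrt n$, so \eqref{traces} shows that
$\Psi(n)=\E|\beta^{(m)}|^2$ is $O(n)$ for each fixed $m$.

By this and \eqref{crude}, Lemma~\ref{poly} applies to $\Psi$ with $q\le C(m+1)$ and
$K=C(m+1)^4$. Thus $\E|\beta^{(m)}|^2\le C(m+1)^{28}n$ for all $m$ and $n$. The last
assertion follows from the triangle inequality in $L^2$.
\end{proof}

Next we construct a weight which removes the bad values of $\sigma$.

\begin{lem}\label{cutoff}
Fix $\e>0$. For all large $n$ there is a Lipschitz function $\omega\colon G^d\to[0,1]$
such that $\Pr[\omega=1]\to1$ as $n\to\infty$, $|\nabla\omega|\le2\sqrt{n\omega}$ almost
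everywhere, and the following hold wherever $\omega>0$.
\begin{enumerate}[\rm(i)]
\item $S_j\ge c$ for all $j$.
\item If $i\ne j$, and $\xi_i,\xi_j\in\g$ are fixed by $\Ad\sigma(w_i)$ and
$\Ad\sigma(w_j)$ respectively, then
$|\langle J_i^*\xi_i,R_j^*\xi_j\rangle|\le3\e|\xi_i||\xi_j|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i\ne j$. For every $g\in F_d$ the words $w_i$ and $gw_jg^{-1}$ do not commute, since
they are not proper powers and are neither equal nor mutually inverse. By
Lemma~\ref{powers}, $\Vert a_L(w_i)^*b\,a_L(w_j)\Vert_\red\to0$ as $L\to\infty$ for every
$b\in\R F_d$, and hence for every $b$ in the norm closure of $\R F_d$. Apply this to
$b=\sum_t\partial_tw_i(\partial_tw_j)^*\psi(s(w_j))$, and fix $L$ for which all these
norms are at most $\e$. Set
\[
N_{ij}(\sigma)=\Vert\Ad\sigma(a_L(w_i))^*\,J_iR_j^*\,\Ad\sigma(a_L(w_j))\Vert,
\]
and let $\lambda_j(\sigma)$ be the least eigenvalue of $S_j$.

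Approximating $\psi$ uniformly by polynomials, we see from Theorem~\ref{strong} that
$N_{ij}\le2\e$ with probability tending to $1$. The same theorem, applied to
$l^2-s(w_j)$, shows that $\lambda_j\ge2c$ with probability tending to $1$. By
Proposition~\ref{score}, the functions $N_{ij}$ and $\lambda_j$ have Lipschitz constants
bounded independently of $n$. The same is then true of
\[
\zeta=\max\Bigl(0,\ \min\bigl(1,\ \min_j(\lambda_j/c-1),\
\min_{i\ne j}(3-N_{ij}/\e)\bigr)\Bigr),
\]
so $|\nabla\zeta|\le\sqrt n$ for large $n$. Take $\omega=\zeta^2$. Property (ii) holds
because $\Ad\sigma(a_L(w_i))$ fixes $\xi_i$, and likewise for $j$.
\end{proof}

To shorten the notation, we write $f(w_j)$ for the random variable $f(\sigma(w_j))$.

\begin{propo}\label{parts}
Let $\omega$ be as in Lemma~\ref{cutoff}, and let $f\colon G\to\R$ and
$\Phi\colon G^d\to[-1,1]$ be smooth. Put $\xi=(\nabla f)(w_j)$. Then
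\[
\bigl|\E[\omega\,\Phi\,(\Delta f)(w_j)]+\E[\omega\,\langle\nabla\Phi,R_j^*\xi\rangle]\bigr|
\le C\sqrt n\,\E[\omega|\xi|^2]^{1/2},
\]
where $C$ does not depend on $\e$.
\end{propo}

\begin{proof}
Consider the vector field $V=R_j^*\xi$ on $G^d$. Let $B\colon\g\to\g$ be the differential
of $\nabla f$ at $\sigma(w_j)$, so that $\tr B=(\Delta f)(w_j)$. Then
\[
\dv V=\sum_\alpha E_\alpha\langle R_jE_\alpha,\xi\rangle
=\langle\beta_j,\xi\rangle+\tr(BJ_jR_j^*).
\]
Where $\omega>0$ we have $J_jR_j^*=1$, and the last term is $(\Delta f)(w_j)$. Since
$\E[\dv(\omega\Phi V)]=0$, the expression to be estimated equals
\[
\bigl|\E[\omega\Phi\langle\beta_j,\xi\rangle]+\E[\Phi\langle\nabla\omega,V\rangle]\bigr|.
\]
Now use $|V|\le C|\xi|$, the bound on $\nabla\omega$, Proposition~\ref{score}, and the
Cauchy--Schwarz inequality.
\end{proof}

\section{The problem for class functions}

The aim of this section is the following.

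\begin{theor}\label{spectra}
If $w_1,\ldots,w_k$ satisfy condition {\rm(ii)} of Theorem~\ref{main}, then
\[
\E\prod_jf_j(w_j)-\prod_j\int f_j\,d\mu\to0
\]
as $n\to\infty$, uniformly in the Borel class functions $f_j\colon G\to[-1,1]$.
\end{theor}

Conjugating the words changes nothing here, so we may keep the assumptions of Section 5.
The Ricci curvature of $G$ is $n/2$. We use three standard consequences
\cite[Chapters 3--5]{BGL}, valid for smooth $f$, smooth $p>0$, and $t>0$:
\begin{gather}
|\nabla e^{t\Delta}f|^2\le e^{t\Delta}|\nabla f|^2,\qquad
|\nabla e^{t\Delta}f|\le(2t)^{-1/2}\sup|f|,\label{gradient}\\
\int p\log p\le\frac1n\int\frac{|\nabla p|^2}{p}\qquad\text{if }\int p\le1.\label{lsi}
\end{gather}
Fix $0<\e<1$, let $\omega$ be given by Lemma~\ref{cutoff}, and let $n$ be large.

We first show that sets of small measure are rarely hit.

\begin{lem}\label{ui}
For every continuous $\phi\colon G\to[0,2]$ and every $M>1$,
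\[
\E[\omega\,\phi(w_j)]\le M\int\phi\,d\mu+\frac{C}{\log M}.
\]
\end{lem}

\begin{proof}
Let $\nu$ be the image of the measure $\omega\,d\mu^d$ under $\sigma\mapsto\sigma(w_j)$.
For $t>0$ let $p_t$ be the density of $e^{t\Delta}\nu$, a smooth positive function, and
put $I=\int|\nabla p_t|^2/p_t$. Apply Proposition~\ref{parts} with $\Phi=1$ and
$f=e^{t\Delta}\log p_t$. Using \eqref{gradient}, we obtain
\[
I=-\int p_t\,\Delta\log p_t=-\int\Delta f\,d\nu
\le C\sqrt n\Bigl(\int|\nabla f|^2\,d\nu\Bigr)^{1/2}\le C\sqrt{nI}.
\]
So $I\le Cn$, and \eqref{lsi} gives $\int p_t\max(\log p_t,0)\le C$. Splitting the
integral according to whether $p_t\le M$, we get
$\int\phi\,p_t\le M\int\phi+C/\log M$. Let $t\to0$.
\end{proof}

Next we show that the functions may be smoothed for a time of order $1/n$.

\begin{propo}\label{flow}
Let $f_j\colon G\to[-1,1]$ be smooth class functions, let $f_{j,t}=e^{t\Delta}f_j$, and
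put $\Lambda(t)=\E[\omega\prod_jf_{j,t}(w_j)]$. Then for $0<\delta\le1$,
\[
|\Lambda(\delta/n)-\Lambda(0)|\le C(\sqrt\delta+\e).
\]
\end{propo}

\begin{proof}
Let $\xi_j=(\nabla f_{j,t})(w_j)$. By \eqref{gradient}, $|\xi_j|\le(2t)^{-1/2}$. As
$f_{j,t}$ is a class function, $\xi_j$ is fixed by $\Ad\sigma(w_j)$. We have
\[
\Lambda'(t)=\sum_j\E[\omega\,\Phi_j\,(\Delta f_{j,t})(w_j)],\qquad
\Phi_j=\prod_{i\ne j}f_{i,t}(w_i),
\]
and $\nabla\Phi_j$ is a linear combination of the vectors $J_i^*\xi_i$, $i\ne j$, with
coefficients in $[-1,1]$. Proposition~\ref{parts} and Lemma~\ref{cutoff}(ii) therefore give
\begin{equation}\label{derivative}
|\Lambda'(t)|\le C\sqrt{n/t}+3k\e\sum_j\E[\omega|\xi_j|^2].
\end{equation}

To control the last sum, note that
$\frac{\partial}{\partial t}f_{j,t}^2=\Delta(f_{j,t}^2)-2|\nabla f_{j,t}|^2$. Applying
Proposition~\ref{parts} with $\Phi=1$ and $f=f_{j,t}^2$, we find
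\[
2\,\E[\omega|\xi_j|^2]\le-\frac d{dt}\E[\omega f_{j,t}(w_j)^2]+C\sqrt{n/t}.
\]
Hence $\int_0^{\delta/n}\E[\omega|\xi_j|^2]\,dt\le C$. It remains to integrate
\eqref{derivative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectra}]
For fixed $n$ we can approximate each $f_j$ by smooth class functions with values in
$[-1,1]$, simultaneously in $L^1$ for $\mu$ and for the distribution of $\sigma(w_j)$. So
we may assume that the $f_j$ are smooth. Fix $0<\delta\le1$ and a positive integer $N$.

We have $f_{j,\delta/n}=\sum_\pi\alpha_{j,\pi}e^{-\delta\kappa_\pi/n}\chi_\pi$, where
$\chi_\pi$ runs over the irreducible characters and $\sum_\pi|\alpha_{j,\pi}|^2\le1$. The
partial sum over $\kappa_\pi\le Nn$ is real; let $\phi_j$ be its truncation to the range
$[-1,1]$. Then
\[
\Vert f_{j,\delta/n}-\phi_j\Vert_{L^2(\mu)}\le e^{-\delta N}.
\]
Apply Lemma~\ref{ui} to $|f_{j,\delta/n}-\phi_j|$ with $M=e^{\delta N/2}$. Together with
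Proposition~\ref{flow} and the fact that $\Pr[\omega=1]\to1$, this gives
\begin{equation}\label{reduction}
\Bigl|\E\prod_jf_j(w_j)-\E\prod_j\phi_j(w_j)\Bigr|
\le C\Bigl(\sqrt\delta+\e+\frac1{\delta N}\Bigr)+o(1).
\end{equation}
Also $|\int f_j-\int\phi_j|\le e^{-\delta N}$.

Represent the highest weight of $\pi$ by $\lambda_1\ge\cdots\ge\lambda_n$ in $\Z^n$,
normalized by $\lambda_{\lceil n/2\rceil}=0$. Since a median minimizes the sum of the
absolute deviations,
\[
\kappa_\pi\ge\sum_{a<b}(\lambda_a-\lambda_b)\ge\frac n2\sum_a|\lambda_a|.
\]
Thus, if $\kappa_\pi\le Nn$, the positive and negative parts of $\lambda$ form a pair of
partitions of total size at most $2N$. For large $n$, the character attached to such a
pair is a polynomial, independent of $n$, in the traces $\tr g^{\pm m}$ with $m\le2N$;
see \cite{Ko}. It follows that $\phi_j(g)$ is a function of
$(\tr g,\ldots,\tr g^{2N})$, taken from a family of functions on $\C^{2N}$ which does not
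depend on $n$, is uniformly bounded, and is equicontinuous on compact sets.

Convergence in distribution is uniform on such families. Applying Theorem~\ref{clt} both
to $w_1,\ldots,w_k$ and to the single word $x_1$, we conclude that
\[
\E\prod_j\phi_j(w_j)-\prod_j\int\phi_j\to0
\]
uniformly in the $f_j$. By \eqref{reduction}, the upper limit of the error in the theorem
is at most $C(\sqrt\delta+\e+1/(\delta N))$. Let $N\to\infty$, and then let
$\delta,\e\to0$.
\end{proof}

\section{The main theorems and some applications}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (ii). Two commuting words which are not proper powers are equal or mutually
inverse, so the $w_j$ are pairwise non-commuting. Let $f_j$ be the indicator function of
$A_j$. By Theorem~\ref{classes} we may replace $f_j$ by $f_j^\natural$, which is a class
function with integral $\mu(A_j)$. Now Theorem~\ref{spectra} gives (i).

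Conversely, let $A=\{g\in G:|\tr g|\le1\}$. By Theorem~\ref{clt}, $\mu(A)\to1-e^{-1}$. If
$w_j=u^m$, where $m\ge2$ and $u$ is not a proper power, then the same theorem gives
$\Pr[\sigma(w_j)\in A]\to1-e^{-1/m}$. If $w_i$ is conjugate to $w_j^{\pm1}$ for some
$i\ne j$, then it never happens that $\sigma(w_i)\in A$ and $\sigma(w_j)\notin A$. In
either case the system is not mixing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
Let $f_b$ be the indicator function of the set of $g\in G$ such that $g^{e_j}\in A_j$ for
all $j$ with $b(j)=b$. Let $\phi_a$ be the product of the $f_b^\natural$ over all $b$ with
$a(b)=a$. By Theorems~\ref{classes} and~\ref{spectra},
\begin{align*}
\Pr[\sigma(w_j)\in A_j\ \text{for all }j]&=\E\prod_bf_b(v_b)
=\E\prod_bf_b^\natural(v_b)+o(1)\\
&=\E\prod_a\phi_a(u_a)+o(1)=\prod_a\int\phi_a\,d\mu+o(1).
\end{align*}
Averaging first over the variables $y_b$ and then over the $z_a$, we see that the last
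product is exactly the probability that $\sigma(\tilde w_j)\in A_j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
(i) By Theorem~\ref{main}, the system $x_1,\ldots,x_d,w$ is mixing. Dividing by
$\prod_i\mu(A_i)\ge\delta^d$, we find that
$\Pr[w(g_1,\ldots,g_d)\in B]=\mu(B)+o(1)$, uniformly in the Borel set $B$.

(ii) The variable $x_1$ occurs exactly once in $x_1v_j$, with exponent $1$. So $x_1v_j$
is not a proper power, is not conjugate to any $(x_1v_i)^{-1}$, and is conjugate to
$x_1v_i$ only if $v_i=v_j$. Apply Theorem~\ref{main}.
\end{proof}

\end{document}
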